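\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dq}{\overline{\partial}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Log}{Log}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[The union problem and rational singularities]
{The union problem on Stein threefolds and rational singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the theorem of Behnke and Stein on increasing unions of Stein domains fails on singular Stein spaces, already in dimension three and already for rational singularities. We construct a non-Stein increasing union of Stein domains which is a relatively compact open subset both of a normal Stein threefold with one singular point and of a Stein threefold with rational singularities. On this domain the $\dq$-operator does not have closed range, and $L^2$-Serre duality breaks down.
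\end{abstract}

\maketitle

\section{Introduction}

Many global problems in Complex Analysis are solved first on a sequence of larger and larger Stein domains, and then by passing to the limit. In $\C^n$, Behnke and Stein \cite{BS} proved that an increasing union of Stein domains is again Stein. Docquier and Grauert \cite{DG} extended this to open subsets of Stein manifolds. Some ambient space is needed, for Forn{\ae}ss \cite{F} found an increasing sequence of Stein manifolds whose limit is not Stein.

For a singular ambient space one arrives at the \emph{union problem}: is an increasing union of Stein open subsets of a Stein space always Stein? Together with the Levi problem, which asks the same for locally Stein subsets, it is one of the main questions in Col\c{t}oiu's survey \cite{C}. The Levi problem has a positive answer for isolated singularities \cite{AN}, whereas the union problem is listed in \cite{C} as open even in that case. In dimension two, Col\c{t}oiu and Tib\u{a}r \cite{CT} proved that such unions have the discrete disk property, and Col\c{t}oiu conjectured that they are Stein. A positive answer in all dimensions was announced in \cite{Al}; our main theorem contradicts it.

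Recently, Kusakabe and Ohsawa \cite{KO} disproved the Levi problem on a four-dimensional normal Stein space, starting from the bundle of C{\oe}ur\'e and Loeb \cite{CL} (see also \cite{P}). Their domain has a compact subset which lies in none of its Stein open subsets. So it is not an increasing union of Stein sets.

The union problem is a question about the range of $\dq$: an increasing union of Stein open sets is Stein precisely if its first cohomology with values in $\OO$ is Hausdorff (\cite{M}, \cite{S}; see \cite{C}, Remark 6.1). The Hausdorff property is also the hypothesis of Ruppenthal's $L^2$-Serre duality on singular spaces (\cite{R}, Theorem 1.4), and he verified it on holomorphically convex sets in certain bidegrees (\cite{R}, Theorem 1.5). He showed moreover that a natural $L^2$-$\dq$-complex resolves the structure sheaf exactly at the rational points (\cite{R}, Corollary 1.3). One may therefore hope that spaces with rational singularities also share the global function theory of manifolds. Our main result shows that they do not.

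\begin{thm}\label{thm:main}
There is a connected complex manifold $D$ of dimension three with the following properties.
\begin{itemize}
\item[(i)] $D$ is the union of Stein domains $D_1\subset\subset D_2\subset\subset\dots$
\item[(ii)] $D$ contains a compact set whose holomorphically convex hull is not compact. In particular, $D$ is not Stein.
\item[(iii)] $D$ is biholomorphic to a relatively compact open subset of a normal Stein threefold $X'$ with exactly one singular point.
\item[(iv)] $D$ is biholomorphic to a relatively compact open subset of a normal Stein threefold $X$ with rational singularities.
\end{itemize}
\end{thm}

The space $X$ is the quotient of $X'$ by an involution; its singularities are not isolated. Taking products with $\C^{n-3}$ gives:

\begin{cor}\label{cor:dim}
In every dimension $n\geq3$, the union problem has a negative answer on a Stein space with rational singularities.
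\end{cor}

Thus only the dimension covered by Col\c{t}oiu's conjecture is not settled here. To state the consequence for $L^2$-theory, let $\dq_w$ be the $\dq$-operator in the sense of distributions on the regular part of a Hermitian complex space, and $\dq_s$ the closure of its restriction to forms supported away from the singular set. Following \cite{R}, we write $H^{p,q}_{w/s,loc}$ for their cohomology on locally square-integrable forms, and $H^{p,q}_{w/s,cpt}$ for the cohomology with compact support.

\begin{cor}\label{cor:serre}
For $D\subset X$ as in Theorem \ref{thm:main}, the spaces $H^{3,1}_{w,loc}(D)$ and $H^{0,1}_{s,loc}(D)$ are non-zero and carry the indiscrete topology, while
$$H^{0,2}_{s,cpt}(D)=H^{3,2}_{w,cpt}(D)=0.$$
So both $L^2$-Serre duality pairings degenerate on $D$.
\end{cor}

Let us describe the construction. The manifold $D$ is an infinite chain with links of two alternating kinds. A link of the first kind lies in $V\times\C^*$, where $V$ is an affine surface in which certain tori have very large hulls. This prevents plurisubharmonic functions from growing along the chain. A link of the second kind lies in $(\C^*)^3$, and cutting the chain in such a link gives a Stein manifold. The main difficulty is to place the whole chain in one Stein space without raising the dimension. We let the links of the second kind wind more and more often around a cycle of rational curves in a resolution. The monodromy of this cycle is hyperbolic, so each passage carries the next link much closer to the singular point, and the chain never meets itself.

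Several ingredients come from earlier work. Closing up holomorphic curves by infinitely many affine blow-ups is the idea of \cite{F}. Hyperbolic toric monodromy is the mechanism of cusp singularities \cite{T} and of \cite{CL}, and Col\c{t}oiu and Joi\c{t}a \cite{CJ} used cycles of rational curves to construct coverings without the disk property. The surface $V$ is a cluster variety of rank two \cite{FZ}, and Lemma \ref{lem:hull} was suggested by the broken lines of Gross, Hacking and Keel \cite{GHK}. Lemma \ref{lem:gallery} is a variant of the convexity of the Tits cone \cite{V}. None of these theories is needed in the proofs.

Section \ref{sec:prelim} contains the preliminaries. The threefolds $X'$ and $X$ are built in Section \ref{sec:X}, and the manifold $D$ in Section \ref{sec:D}. The last section completes the proofs.

\section{Preliminaries}\label{sec:prelim}

\subsection{Results from the literature}
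We use the following standard theorems.
\begin{itemize}
\item[(A)] A complex manifold with a continuous strictly plurisubharmonic exhaustion function is Stein \cite{N}.
\item[(B)] Let a complex manifold $M$ have a smooth exhaustion function which is minimal exactly on a connected compact analytic set $E$ of positive dimension, and strictly plurisubharmonic outside $E$. Then there is a proper map $\pi:M\to X'$ onto a normal Stein space which contracts $E$ to a point $0$ and is biholomorphic elsewhere \cite{G2}.
\item[(C)] In (B), $(R^i\pi_*\OO_M)_0=\varprojlim_k H^i(M,\OO_M/\mathcal I_E^k)$ for $i>0$ \cite{G1}.
\item[(D)] If $F$ is a nef and big divisor on a projective manifold $Y$, then $H^i(Y,\OO(K_Y+F))=0$ for $i>0$ (\cite{L}, Theorem 4.3.1).
\item[(E)] An increasing union $D$ of Stein open sets with $H^1(D,\OO)=0$ is Stein (\cite{M}, \cite{S}).
\end{itemize}
We also use that the maximum of a plurisubharmonic function over the torus $\{|z_i|=e^{\alpha_i}\}$ is a convex function of $\alpha$. We write $\log_+=\max(\log,0)$.

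\subsection{Galleries of triangles}
Fix an integer $m\geq8$. A \emph{triangle} is a basis $\{A,B,C\}$ of $\Z^3$, and also the closed cone which it spans. We call $A,B,C$ its \emph{vertices}. The coefficients of a point of $\R^3$ in this basis are its \emph{coordinates} with respect to the triangle. The \emph{neighbour} across the edge $AB$ is $\{A,B,C'\}$, where
$$C+C'=m(A+B).$$
A \emph{gallery} is a finite sequence of triangles, each a neighbour of its predecessor, in which no edge is crossed twice in succession. Each step brings in one \emph{new} vertex.

\begin{lem}\label{lem:pos}
Let $f:\R^3\to\R$ be linear and put $\delta=f(A)+f(B)$. Assume that
$$f(A)\geq-\delta,\qquad f(B)\geq-\delta,\qquad f(C)\leq2\delta.$$
Consider a gallery which leaves $\{A,B,C\}$ across $AB$. Then the same assumption holds at every edge crossed, and $f\geq(m-2)\delta\geq0$ at every new vertex.
\end{lem}

\begin{proof}
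Adding the first two inequalities gives $\delta\geq0$. Moreover, $f(C')\geq(m-2)\delta$ and $f(B)=\delta-f(A)\leq2\delta$. For the edge $AC'$ we get $\delta'=f(A)+f(C')\geq(m-3)\delta\geq\delta$, so the assumption holds there with $\delta'$ in place of $\delta$. The edge $BC'$ is symmetric. Now use induction.
\end{proof}

\begin{lem}\label{lem:gallery}
Every gallery has the following properties.
\begin{itemize}
\item[(a)] Its triangles have disjoint interiors. Their union is the cone over a convex polygon, and every vertex is a corner of this polygon.
\item[(b)] The sum of two coordinates with respect to any one of its triangles vanishes at one vertex of the gallery and is at least $1$ at all the others.
\item[(c)] Let $\lambda_1,\lambda_2,\lambda_3$ be the coordinates of the first triangle, with $\lambda_3=0$ on the edge crossed first. At every new vertex,
$$\lambda_3\leq0,\qquad\lambda_1\leq2\lambda_2,\qquad\lambda_2\leq2\lambda_1.$$
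\item[(d)] The value of $\lambda_1+\lambda_2+\lambda_3$ at the first new vertex is $2m-1$. From one new vertex to the next it is multiplied by a factor between $2$ and $2m$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\{A,B,C\}$ belong to the gallery. By Lemma \ref{lem:pos}, the coordinate belonging to $C$ is positive at all vertices other than $A,B$ which can be reached without crossing $AB$. The coordinate belonging to $C'$ in the neighbour is its negative. So the interiors are disjoint, and the union lies in the half-spaces defined by the uncrossed edges. Conversely, take a point in all these half-spaces. If one of its coordinates in the current triangle is negative, cross the corresponding edge. We never turn back, so we end in a triangle containing the point. This proves (a).

Parts (b) and (c) follow by applying Lemma \ref{lem:pos} to the sum of two coordinates, and to $-\lambda_3$, $2\lambda_2-\lambda_1$, $2\lambda_1-\lambda_2$. For $f=\lambda_1+\lambda_2+\lambda_3$, all values are positive, so each new value lies between $m-2$ and $m$ times the sum of the values on the crossed edge. After the first step this edge contains the previous new vertex, which carries the largest value so far. This gives (d).
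\end{proof}

\subsection{Hulls of tori in an affine surface}
Let
$$V=\{(x,y,\xi,\eta)\in\C^4:\ x\xi=1-y^7,\ \ y\eta=1-x^7\}.$$
This is the blow-up of $\C^2$ in the points $(0,\zeta)$ and $(\zeta,0)$ with $\zeta^7=1$, minus the strict transforms of the two axes. It contains $(\C^*)^2$. Let $V(t)$ be the compact set on which $|x|,|y|,|\xi|,|\eta|\leq e^t$.

\begin{lem}\label{lem:hull}
Let $\mu\geq6$ and $\beta=(\beta_1,\beta_2)\in[\mu,2\mu]^2$. Let $\varphi$ be continuous and plurisubharmonic near $V(20\mu)$. For $\alpha\in[-2\mu,2\mu]^2$, let $U(\alpha)$ be the maximum of $\varphi$ on $\{|x|=e^{\alpha_1},|y|=e^{\alpha_2}\}$. Then
$$U(-2\mu,-\mu)\leq U(\beta)\qquad\text{and}\qquad U(\beta/2)\leq U(\beta).$$
\end{lem}

\begin{proof}
The tori in question lie in $V(20\mu)$. Put $Q_1=(-2\mu,-\mu)$ and $Q_2=(-\mu,-2\mu)$. On the annulus $e^{-2\mu}\leq|y|\leq e^{\beta_2}$ consider the harmonic function
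$$\tau=\frac{\beta_2-\log|y|}{\beta_2+2\mu},$$
and the harmonic function $h$ with boundary values $\log|1-y^7|$. By the maximum principle, $|h-7\beta_2(1-\tau)|\leq1$. The function $g=h-\log|1-y^7|$ is non-negative, zero on the boundary, and harmonic off the seventh roots of unity. For $0\leq\theta\leq1$, let $\Sigma_\theta$ be the set of points over the annulus with $y^7\neq1$ and
$$\log|x|=(1-\tau)\beta_1-\tau\mu-\theta g(y).$$
On $\Sigma_\theta$ we have $|x|,|y|\leq e^{2\mu}$ and
$$\log|\xi|\leq h+\mu\leq15\mu+1,\qquad\log|\eta|\leq16\mu+1.$$
So $\Sigma_\theta\subset V(20\mu)$. The maximum of $\varphi$ on the circle of $\Sigma_\theta$ over $y$ is therefore bounded. It is subharmonic off the roots of unity, since locally the radius of the circle is the modulus of a holomorphic function. The maximum principle gives
$$\varphi\leq(1-\tau)U(\beta)+\tau U(Q_2)\quad\text{on }\Sigma_\theta.$$
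On $|y|=e^{-\mu}$ we have $2/3\leq\tau\leq3/4$. There,
$$-\mu\leq(1-\tau)\beta_1-\tau\mu\leq0,\qquad g\geq7\beta_2(1-\tau)-2\geq\tfrac73\mu-2\geq2\mu.$$
Hence every point of the torus belonging to $Q_1$ lies on some $\Sigma_\theta$, and
$$U(Q_1)\leq(1-\tau_1)U(\beta)+\tau_1U(Q_2)$$
with $0<\tau_1<1$. Exchanging $x$ and $y$ gives such an inequality with $Q_1$ and $Q_2$ exchanged. Together they imply $U(Q_1),U(Q_2)\leq U(\beta)$. Finally, $-\beta$ lies in the cone spanned by $Q_1$ and $Q_2$. So $0$ and $\beta/2$ lie in the convex hull of $\beta,Q_1,Q_2$, and the convexity of $U$ finishes the proof.
\end{proof}

\section{The threefolds}\label{sec:X}

\subsection{A plumbing construction}
A \emph{cube} is a copy of the open unit polydisc in $\C^3$, with coordinates $z_1,z_2,z_3$. We glue two kinds of \emph{pieces} along cubes. Each piece is the unit disc or bidisc bundle in a vector bundle, and its zero section is its \emph{core}.

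Let $S$ be the blow-up of $\PP^1\times\PP^1$ in the $28$ points $(0,\zeta)$, $(\infty,\zeta)$, $(\zeta,0)$, $(\zeta,\infty)$ with $\zeta^7=1$. Let $Z$ be the strict transform of the four lines $x=0,\infty$ and $y=0,\infty$. Let $B$ be the total transform of the two lines at infinity. Then $K_S\sim-Z$ and $V=S\setminus(Z\cup B)$. As $Z$ is equivalent to $2B$ minus the exceptional curves, $Z+m_0B$ is very ample for some $m_0\geq1$. From now on,
$$m=2m_0+6,\qquad H=Z+mB.$$
Let $L$ be the total space of $\OO_S(-H)$. The canonical section of $\OO_S(H)$ is a fibrewise linear function $w$ on $L$. It identifies $L|_V$ with $V\times\C$. The formula
$$J(x,y,w)=\big(1/x,\,1/y,\,w(xy)^m\big)$$
defines a holomorphic involution of $L$. Near the fibres over the \emph{corners} $(0,0)$ and $(\infty,\infty)$ we use the coordinates
\begin{equation}\label{eq:cubes}
z=\Big(2x,\,2y,\,\frac{w}{4xy}\Big)\qquad\text{and}\qquad z=\Big(\frac2x,\,\frac2y,\,\frac{w(xy)^{m+1}}4\Big),
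\end{equation}
respectively. They define cubes $\Delta_+,\Delta_-\subset L$, which $J$ exchanges, preserving the coordinates. Choose a $J$-invariant continuous metric $\|\cdot\|$ on $L$ which equals $|z_3|$ over the closed bidiscs $|z_1|,|z_2|\leq1$. The first kind of piece is $N=\{\|\cdot\|<1\}$.

The second kind is a \emph{tube}. Glue two copies of $\C^3$ by
\begin{equation}\label{eq:tube}
(\zeta_1',\zeta_2',\zeta_3')=(\zeta_1\zeta_3^m,\ \zeta_2\zeta_3^m,\ 1/\zeta_3).
\end{equation}
This gives the total space of $\OO_{\PP^1}(-m)^{\oplus2}$. The tube is the subset where the fibre norm $\max(|\zeta_1|,|\zeta_2|)\max(1,|\zeta_3|)^m$ is less than $1$. Its ends $|\zeta_3|<1$ and $|\zeta_3'|<1$ are cubes. To \emph{join the $i$-th axes} of two cubes, we identify them with the ends of a tube so that their $i$-th coordinates become $\zeta_3$ and $\zeta_3'$. The junction is \emph{straight} if the remaining coordinates, in their natural order, become $(\zeta_1,\zeta_2)$ and $(\zeta_1',\zeta_2')$. It is \emph{crossed} if they become $(\zeta_1,\zeta_2)$ and $(\zeta_2',\zeta_1')$.

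A \emph{sheet} consists of $N$ and four further cubes $\Delta_\pm',\Delta_\pm''$. For each sign, a straight tube joins the third axes of $\Delta_\pm$ and $\Delta_\pm'$, and another one joins the second axes of $\Delta_\pm'$ and $\Delta_\pm''$. Now take two sheets. The unused axes are the first axis of $\Delta'_\pm$ and the first and third axes of $\Delta_\pm''$. Join each of them by a crossed tube to the same axis in the other sheet.

We call the result $M$. It is Hausdorff, because a sequence leaving a cube can converge in a piece only if $|z_i|\to1$ for some axis in the core of that piece, while the coordinates normal to that core have limits of modulus less than $1$. Exchanging the sheets defines a holomorphic involution $\iota$ of $M$. The union $E$ of the cores is compact and connected. It consists of two copies of $S$ and $14$ rational curves, which meet only in the centres of the cubes. We call these points \emph{nodes}.

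\subsection{Contraction of $E$}

\begin{lem}\label{lem:rho}
Near $E$ there is a smooth $\iota$-invariant function $\rho$ which vanishes on $E$ and is positive and strictly plurisubharmonic outside $E$.
\end{lem}

\begin{proof}
On a tube $W$ put $\rho_W=(|\zeta_1|^2+|\zeta_2|^2)\sum_{l=2}^{m-2}|\zeta_3|^{2l}$. On a copy $W$ of $N$ put $\rho_W=\sum|f_iw|^2$. Here the $f_i$ are a basis of those sections of $\OO_S(H)$ which vanish to second order at both corners. These include the products of sections of the very ample bundle $\OO_S(H-2B)$ with the sections $x^2,y^2$ of $\OO_S(2B)$, whose only common zeros are the corners.

In both cases $\rho_W$ is a sum of squared moduli of fibrewise linear holomorphic functions. These functions define an immersion without zeros outside the core and the fibres over the nodes. In each cube of $W$ they vanish to second order along the other cores.

Choose $0\leq\chi_W\in C^\infty_{cpt}(W)$ equal to $1$ near the core, and put $\rho=\sum_W\chi_W\rho_W$. Near a node, $\rho$ is the sum of the $\rho_W$ for the pieces containing it. A point of the cube outside $E$ lies neither in the core nor in the fibre over the node for at least one tube. So $\rho$ is positive and strictly plurisubharmonic at such points.

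Near any other point of the core of $W$, take base coordinates $t$ and linear fibre coordinates $\omega$. By homogeneity in $\omega$, the Levi form of $\rho_W$ is at least $c(|d\omega|^2+|\omega|^2|dt|^2)$ with $c>0$. The other terms of $\rho$ vanish to fourth order along $\omega=0$. Their Levi forms are therefore $O(|\omega|^2)(|d\omega|^2+|\omega|^2|dt|^2)$, and they are absorbed. Finally, replace $\rho$ by $\rho+\rho\circ\iota$.
\end{proof}

For small $\eps>0$, the sets $M_\eps=\{\rho<\eps\}$, taken inside a fixed small invariant neighbourhood of $E$, form a basis of relatively compact neighbourhoods of $E$. Fix a small $\eps_0$. By (B), applied to $1/(\eps_0-\rho)$, there is a contraction
$$\pi:M_{\eps_0}\longrightarrow X'$$
of $E$ to a point $0$ of a normal Stein threefold $X'$, which is smooth outside $0$. The involution descends to $X'$, and $X=X'/\iota$ is a normal Stein threefold.

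\subsection{Rationality}

\begin{prop}\label{prop:rational}
The space $X$ has rational singularities.
\end{prop}

\begin{proof}
We first show that restriction gives isomorphisms
\begin{equation}\label{eq:DB}
(R^i\pi_*\OO_M)_0\cong H^i(E,\OO_E)\qquad\text{for }i>0.
\end{equation}
Let $\mathcal I_W$ be the ideal of the core of $W$, and consider the ideals $\bigcap_W\mathcal I_W^{k_W}$. Start with all $k_W=1$. Raise the exponents one at a time, so that they never differ by more than $1$. In the cubes all these ideals are monomial, and one sees at once that they are cofinal with the powers of $\mathcal I_E$. By (C), it suffices to show that the successive quotients have no higher cohomology.

Raising $k_W$ from $k$ to $k+1$ produces a subsheaf of $\mathcal I_W^k/\mathcal I_W^{k+1}$, defined by vanishing conditions of order at most $k+1$ at the two nodes. For a tube, this is a direct sum of line bundles on $\PP^1$ of degree at least $km-2(k+1)\geq0$. For a copy of $N$, it is $\OO_S(kH)\otimes\mathfrak m_+^{l_+}\mathfrak m_-^{l_-}$, where $\mathfrak m_\pm$ are the ideals of the corners and $l_\pm\leq k+1$. Blow up the corners, with exceptional curves $F_\pm$. On the resulting surface, $kH-l_+F_+-l_-F_-$ minus the canonical divisor equals
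$$(k+1)(Z+m_0B)+(l_++1)(B-F_+)+(l_-+1)(B-F_-)+m'B,$$
where $m'\geq k(m-2m_0-6)=0$. Every term is nef and the first one is big. So (D) applies, and \eqref{eq:DB} follows.

The components of $E$ are rational. A holomorphic function on $E$ is a family of holomorphic functions on the components which agree at the nodes. Hence $H^i(E,\OO_E)=H^i(\Gamma,\C)$, where $\Gamma$ is the incidence graph of components and nodes. By construction $\Gamma/\iota$ is a tree. So the $\iota$-invariant part of \eqref{eq:DB} vanishes. This invariant part is the $i$-th direct image of the structure sheaf under the modification $M_{\eps_0}/\iota\to X$. Since $M_{\eps_0}/\iota$ has quotient singularities, which are rational, the Leray spectral sequence shows that $X$ has rational singularities.
\end{proof}

\section{The domain}\label{sec:D}

\subsection{Auxiliary functions and constants}
On $V\times\C^*$ define
\begin{gather*}
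r=-\log|w|,\qquad\nu=r-m\log_+|x|-m\log_+|y|,\\
\Theta=\log\max(|2x|,|2y|),\qquad\Psi=r+3\Theta.
\end{gather*}
These functions are continuous, because $x$ and $y$ have no common zero on $V$. The functions $-\nu$ and $\Psi$ are plurisubharmonic. The function $\nu$ is $J$-invariant, and it equals $-\log|z_1z_2z_3|$ on $\Delta_\pm$. We define $\nu$ by the same formula on all other cubes of $M$. It is then $\iota$-invariant.

Fix $\eps<\eps_0$ so small that every point of $M_\eps$ has fibre norm less than $e^{-1}$ in some piece. Call the subsets $|z_1|,|z_2|\leq e^{-1}$ of $\Delta_\pm$ the \emph{inner parts}. Then:
\begin{equation}\label{eq:inner}
\text{a point of $N\cap M_\eps$ outside the inner parts has }\|\cdot\|<e^{-1}.
\end{equation}
Fix $d>0$ such that all points of fibre norm at most $e^{-d}$ in some piece lie in $M_\eps$.

The bundle $\OO_S(H)$ is generated by sections which are polynomials in $x,y,\xi,\eta$. So $\|\cdot\|\leq\mathrm{const}\cdot|w|e^{m_1t}$ over $V(t)$ for all $t\geq0$, with some $m_1\geq m$. Put $\kappa=1/(100m_1)$ and
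$$\mathcal B(R)=V(20\kappa R)\times\{|w|=e^{-R}\}.$$
The equation $x\xi+y^7=1$ gives $\Theta\geq-20\kappa R$ on $\mathcal B(R)$. We can thus fix $R_0$ with $\kappa R_0\geq\max(6,4d)$ such that, for all $R\geq R_0$,
\begin{equation}\label{eq:BR}
\|\cdot\|\leq e^{-d},\qquad\nu\geq R/2,\qquad\Psi\leq2R,\qquad\Theta>-r/4\qquad\text{on }\mathcal B(R).
\end{equation}

\subsection{Passages}
Define $u_l\in\Z^3$ for $l\in\Z$ by $u_l+u_{l+3}=m(u_{l+1}+u_{l+2})$, with $u_0,u_1,u_2$ the standard basis. For odd $n\geq3$ consider the following gallery of ordered triangles:
\begin{gather*}
\sigma_{-2}=(u_0,v,s),\qquad\sigma_{-1}=(u_0,v,u_2),\\
\sigma_i=\begin{cases}(u_i,u_{i+1},u_{i+2})&\text{for even }i,\\(u_{i+2},u_{i+1},u_i)&\text{for odd }i,\end{cases}\qquad0\leq i\leq n,\\
\sigma_{n+1}=(u_{n+2},v',u_n),\qquad\sigma_{n+2}=(v'',u_n,v'),\qquad\sigma_{n+3}=(v'',u_n,s').
\end{gather*}
The vectors $v,s,v',v'',s'$ are determined by the condition that consecutive triangles be neighbours. We call $\sigma_{-2},\sigma_{-1}$ \emph{early}, $\sigma_0,\dots,\sigma_n$ \emph{middle}, and the last three triangles \emph{late}. Their union $\Pi_n$ is the cone over a convex polygon. Its corners, in cyclic order, are
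\begin{equation}\label{eq:order}
s,\ u_0,\ u_1,u_3,\dots,u_n,\ s',\ v'',\ v',\ u_{n+2},\ u_{n+1},u_{n-1},\dots,u_2,\ v.
\end{equation}
Let $\Omega_n$ be the open hexagonal cone spanned by $s,u_0,u_n,s',v'',v$. It contains the interiors of $\sigma_{-2}$ and $\sigma_{n+3}$. Four of its faces are edges of these two triangles. The other two are the chords $u_0u_n$ and $vv''$.

Let $T=(\C^*)^3$, and let $\Log:T\to\R^3$ be given by $-\log|\cdot|$ in each coordinate. An ordered triangle determines monomial coordinates on $T$, and these map the part of $T$ over its interior into a cube. Passing to a neighbour changes them as in \eqref{eq:tube}. Choose a sign, and send the parts over the triangles successively to the cubes
$$\Delta_\pm,\ \Delta'_\pm,\ \underbrace{\Delta''_\pm,\dots,\Delta''_\pm}_{n+1},\ \Delta'_\pm,\ \Delta'_\pm,\ \Delta_\pm.$$
We start in the first sheet and change the sheet whenever two consecutive symbols agree. The orderings of the triangles match the straight and crossed tubes. So we obtain a local biholomorphism
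$$q_{n,\pm}:\Log^{-1}(\Omega_n)\longrightarrow M\setminus E.$$
It ends in the first sheet, since $n+1$ is even.

\begin{lem}\label{lem:simple}
Let $p,p^*\in\Omega_n$ be interior points of different triangles $\sigma_i,\sigma_j$. Assume that both triangles are middle, or that $\{i,j\}=\{n+1,n+2\}$. Then the coordinates of $p$ in $\sigma_i$ differ from those of $p^*$ in $\sigma_j$.
\end{lem}

\begin{proof}
Otherwise $p^*=gp$, where $g$ is the linear map taking the ordered basis $\sigma_i$ to $\sigma_j$.

Suppose that $\{i,j\}=\{n+1,n+2\}$. Then $g$ exchanges $u_{n+2}$ with $v''$, and $v'$ with $u_n$. So it exchanges the two sides of the chord $u_{n+2}v''$. By \eqref{eq:order}, $\Omega_n$ lies on one side of this chord, a contradiction.

Suppose that both triangles are middle. By \eqref{eq:order}, $p$ and $p^*$ lie in the interior of the cone $Q$ spanned by $u_0,u_2,u_n,u_{n+2}$. The map $g$ is a shift $u_l\mapsto u_{l+c}$ with $c\neq0$ even, or a reversal $u_l\mapsto u_{c-l}$ with $c$ odd. In both cases $gQ$ is the image of $Q$ under an even shift. Apply Lemma \ref{lem:gallery}(a) to a long gallery of triangles $\{u_l,u_{l+1},u_{l+2}\}$. The even vertices lie in order along one side of the polygon, and the odd ones along the other. Hence distinct even shifts of $Q$ have disjoint interiors. This leaves only the reversal with $c=n+2$. It exchanges $v$ with $v'$, and $u_0$ with $u_{n+2}$, so it exchanges the two sides of the chord $vv'$. Again $\Omega_n$ lies on one side of this chord, a contradiction.
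\end{proof}

Let $\lambda_i$ be the coordinates of $\sigma_{-2}$ and $\lambda_i'$ those of $\sigma_{n+3}$. Define on $\R^3$
\begin{align*}
\nu^-&=\lambda_1+\lambda_2+\lambda_3,&\Psi^-&=\nu^--3\min(\lambda_1,\lambda_2),\\
\nu^+&=\lambda_1'+\lambda_2'+\lambda_3',&\Psi^+&=\nu^++m(\lambda_1'+\lambda_2')+3\max(\lambda_1',\lambda_2')+(m+3)\log4.
\end{align*}
We regard these also as functions on $T$. The functions $\nu^\pm$ are linear and $\Psi^\pm$ are convex. By \eqref{eq:cubes}, $\nu^-$ and $\Psi^-$ are the expressions of $\nu$ and $\Psi$ in $\Delta_+$, while $\nu^+$ and $\Psi^+$ are their expressions in $\Delta_-$. On each triangle, $\nu\circ q_{n,\pm}$ is the sum of the coordinates; we denote it by $\nu$, too.

Run through the gallery backwards. The last five new vertices are $u_2,u_1,u_0,v,s$. Put $\Lambda_n=\nu^+(u_2)$ and $C_0=(2m)^4$. Lemma \ref{lem:gallery}(d) gives $\Lambda_n\geq2^n$ and
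\begin{equation}\label{eq:compare}
\begin{aligned}
\nu\leq\nu^+&\leq C_0\Lambda_n\nu&&\text{on }\Pi_n,\\
\nu^+&\geq\Lambda_n\nu&&\text{on the early triangles},\\
\nu^+&\leq C_0\nu&&\text{on the late triangles}.
\end{aligned}
\end{equation}
By parts (a) and (b) of that lemma, $0\leq\lambda_1',\lambda_2'\leq\nu^+$ on $\Pi_n$. Hence
\begin{equation}\label{eq:psi}
\nu^+\leq\Psi^+\leq6m\,\nu^+\qquad\text{on }\Pi_n\cap\{\nu^+\geq1\}.
\end{equation}
Finally, parts (c) and (d), applied in the forward direction, give
\begin{equation}\label{eq:late}
\Psi^-\leq0\quad\text{and}\quad\nu^-\geq\nu^+\qquad\text{on }\sigma_{n+3}.
\end{equation}

\subsection{Definition of $D$}
Put $C=72mC_0$, $a_0=R_0-1$ and $b_0=R_0+1$. Given $a_k$ and $b_k$, set
$$a_{k+1}=\Lambda_{n_k}a_k/3,\qquad b_{k+1}=C\Lambda_{n_k}b_k,$$
where the odd number $n_k\geq3$ is chosen so large that
\begin{equation}\label{eq:gap}
a_{k+1}>C^2b_k.
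\end{equation}
Regard $N$ as part of the first sheet, and let $q_k=q_{n_k,\pm}$ with the sign $(-1)^k$. For $k\geq0$ define open sets
\begin{align*}
G_k&=\{z\in N\cap(V\times\C^*):\ J^kz\in M_\eps,\ \ \nu>a_k,\ \ \Psi<b_k,\ \ \Theta>-r/4\},\\
P_k&=\{z\in\Log^{-1}(\Omega_{n_k}):\ q_kz\in M_\eps,\ \ \nu^->a_k,\ \ \Psi^-<b_k,\\
&\hspace{17em}\nu^+>a_{k+1},\ \ \Psi^+<b_{k+1}\}.
\end{align*}
On $G_k$ we have $\Psi>r/4$, and so
\begin{equation}\label{eq:G}
a_k<\nu\leq r<4b_k.
\end{equation}
The set $G_0$ does not meet $\Delta_-$, because $\Psi>\nu+3\log4$ there.

Identify $G_k\cap\Delta_+$ with a set over the interior of $\sigma_{-2}$, by using the same coordinates. By \eqref{eq:compare}, \eqref{eq:psi} and \eqref{eq:G},
\begin{equation}\label{eq:margin1}
\nu^+>3a_{k+1}\quad\text{and}\quad\Psi^+\leq b_{k+1}/3\qquad\text{on }G_k\cap\Delta_+.
\end{equation}
So this set becomes an open subset of $P_k$. In the same way, identify $G_{k+1}\cap\Delta_-$ with a set over the interior of $\sigma_{n_k+3}$. By \eqref{eq:late},
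\begin{equation}\label{eq:margin2}
\nu^-\geq a_k+1\quad\text{and}\quad\Psi^-\leq0\qquad\text{on }G_{k+1}\cap\Delta_-.
\end{equation}
As $\Theta>0$ on $\Delta_-$, this set is exactly the part of $P_k$ over the interior of $\sigma_{n_k+3}$.

Let $D$ be obtained from the chain $G_0,P_0,G_1,P_1,\dots$ by these identifications. It is Hausdorff. Indeed, suppose that a sequence in an overlap converges in both links. The limit has $|z_3|<1$ because it lies in $N$, and $|z_1|,|z_2|<1$ because it lies over $\Omega_{n_k}$. So it belongs to the overlap. The maps $J^k$ on $G_k$ and $q_k$ on $P_k$ combine to a local biholomorphism
$$q:D\longrightarrow M_\eps\setminus E.$$

\subsection{The embedding}

\begin{prop}\label{prop:embed}
The composition of $q$ with $M\to M/\iota$ is injective.
\end{prop}

\begin{proof}
If two distinct points had the same image, the same would hold for an open set of nearby points. So it suffices to consider points which are mapped into a cube or into the torus part of a copy of $N$. Two such points with the same image have the same value of $\nu$.

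On $P_k$ we have $a_{k+1}<\nu^+<b_{k+1}$. So \eqref{eq:compare} and \eqref{eq:G} show that $\nu$ takes values in
$$I_k=(a_k/C,\ Cb_k)$$
on the late part of $P_{k-1}$, on $G_k$, and on the early part of $P_k$. On the middle part of $P_k$ it takes values in $(a_k/C,\,b_{k+1})$. By \eqref{eq:gap}, the intervals $I_k$ are pairwise disjoint.

The points mapped to $N$ with $\nu\in I_k$ lie in $G_k$ or in the part of $P_k$ over $\sigma_{-2}$. By construction, the union of these two sets is a subset of $N$ on which $q=J^k$.

The points mapped to a cube $\Delta'_\pm$ with $\nu\in I_k$ lie in $P_k$ over $\sigma_{-1}$, or in $P_{k-1}$ over $\sigma_{n_{k-1}+1}$ or $\sigma_{n_{k-1}+2}$. The two passages use opposite signs, and Lemma \ref{lem:simple} separates the last two triangles.

The points mapped to a cube $\Delta''_\pm$ lie in the middle parts. The middle parts of $P_k$ and $P_{k+1}$ use opposite signs. Those of $P_k$ and $P_l$ with $l\geq k+2$ have disjoint ranges of $\nu$, by \eqref{eq:gap}. Within one middle part, Lemma \ref{lem:simple} applies.
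\end{proof}

\subsection{Stein open subsets}
Let $D^{(j)}$ be the union of $G_0,P_0,\dots,G_j$ and the part of $P_j$ where $\lambda_3'<0$. The $D^{(j)}$ form an increasing sequence of open sets with union $D$.

\begin{prop}\label{prop:stein}
Each $D^{(j)}$ is Stein.
\end{prop}

\begin{proof}
We add up finitely many continuous plurisubharmonic functions on $D^{(j)}$. The first is $-\log(\eps-\rho\circ q)$, which is strictly plurisubharmonic and bounded below.

For $0\leq k\leq j+1$, let $\nu_k$ be equal to $\nu^+$ on $P_{k-1}$, to $\nu$ on $G_k$, and to $\nu^-$ on $P_k$. Define $\Psi_k$ in the same way. The functions
$$\log_+\frac1{\nu_k-a_k}\qquad\text{and}\qquad\log_+\frac1{b_k-\Psi_k}$$
are plurisubharmonic on the union of these links. By \eqref{eq:margin1} and \eqref{eq:margin2}, they vanish on the overlaps with $G_{k-1}$ and $G_{k+1}$. So we can extend them by zero.

For $k\leq j$, consider the two chords bounding $\Omega_{n_k}$. For each, choose a linear form $\ell$ which vanishes on it and is at least $1$ at the other four corners of the hexagon. By \eqref{eq:inner}, a point of $P_k$ over the first or last triangle has third coordinate at least $1$, or else both other coordinates at least $1$. Hence $\ell\geq1$ at such points, and $\log_+(1/\ell)$ extends by zero from $P_k$. For $k=j$ we use also $\ell=-\lambda_3'$. This form is a positive integer at the vertices of $\sigma_{-2}$. So $\ell\geq\nu\geq1$ on the overlap with $G_j$, and $\log_+(1/\ell)$ again extends by zero.

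By (A), it remains to show that the sum is an exhaustion function. Every point of $D^{(j)}$ is of at least one of the following types:
\begin{itemize}
\item[(1)] it lies in some $G_k$, outside the inner parts;
\item[(2)] it lies in some $P_k$, and if it lies over the interior of the first or last triangle, then it lies in the inner part.
\end{itemize}
Indeed, a point of $G_k$ in an inner part belongs to $P_{k-1}$ or $P_k$. A point of $P_k$ over the interior of the last triangle belongs to $G_{k+1}$. A point of $P_k$ over the interior of the first triangle and outside the inner part has $\Theta>-1>-r/4$, so it belongs to $G_k$.

Take a sequence on which the sum is bounded. We may assume that the type and the index $k$ are constant. The defining inequalities which involve $\rho$, $a_k$, $b_k$, $a_{k+1}$, $b_{k+1}$ or one of the forms $\ell$ then remain strict in the limit.

In case (1), $r$ is bounded by \eqref{eq:G}, and $\|\cdot\|<e^{-1}$ by \eqref{eq:inner}. Since $H$ has support $S\setminus V$, the quotient $\|\cdot\|/|w|$ is an exhaustion function of $V$. So a subsequence converges in $N\cap(V\times\C^*)$. The limit satisfies $\Theta\geq-1>-r/4$, and it lies in $G_k$.

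In case (2), $\nu^+<b_{k+1}$ shows that a subsequence converges in $T$. The limit lies over the closed hexagon, and not over the two chords. It does not lie over one of the other four faces either, since the condition in (2) keeps the sequence away from them. So it lies in $P_k$, and in $D^{(j)}$.
\end{proof}

\subsection{A non-compact hull}
For $R\geq R_0$ consider the torus
$$K(R)=\{|x|=e^{-2\kappa R},\ |y|=e^{-\kappa R},\ |w|=e^{-R}\}\subset\mathcal B(R)\cap\Delta_+.$$
On it, $\nu=R$ and $\Psi<R$. So $K(R_0)\subset G_0$ by \eqref{eq:BR}.

\begin{prop}\label{prop:hull}
There are numbers $R_k\to\infty$ such that $K_k=K(R_k)$ lies in $G_k$ and
$$\max_{K_{k+1}}\varphi\leq\max_{K_k}\varphi$$
for every continuous plurisubharmonic function $\varphi$ on $D$.
\end{prop}

\begin{proof}
Suppose that $K_k\subset G_k$ and $R_k\geq R_0$. As a subset of $P_k$, the torus $K_k$ is the fibre of $\Log$ over a point $p\in\sigma_{-2}$. The three coordinates of $p$ are at least $\kappa R_0/4$.

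Extend the coordinates $x,y,w$ of $G_{k+1}$ to $T$ by the second formula in \eqref{eq:cubes}. Then
$$\log|x|=\lambda_1'+\log2,\qquad\log|y|=\lambda_2'+\log2,\qquad r=\nu^++m\log|xy|$$
are affine coordinates on $\R^3$. Let $(\beta_1^*,\beta_2^*,R)$ be their values at $p$, and put $R_{k+1}=R$. From $\nu^+(p)\leq R\leq\Psi^+(p)$, together with \eqref{eq:compare} and \eqref{eq:margin1}, we get
$$R\geq\Lambda_{n_k}R_k,\qquad3a_{k+1}<R\leq b_{k+1}/3.$$
Hence $\mathcal B(R)\subset G_{k+1}$ by \eqref{eq:BR}, and in particular $K_{k+1}\subset G_{k+1}$.

Apply Lemma \ref{lem:gallery}(c) to the reversed gallery. It gives $1/2\leq\beta_1^*/\beta_2^*\leq2$ and $\lambda_3'(p)\leq0$. Thus $R\leq(m+1)(\beta_1^*+\beta_2^*)$, and
$$\min(\beta_1^*,\beta_2^*)\geq\frac{R}{3m+3}>\kappa R=:\mu.$$
So there is $0<\theta<1$ with $\beta=\theta\beta^*\in[\mu,2\mu]^2$. Let $p'$ and $p''$ be the points with affine coordinates $(\beta,R)$ and $(\beta/2,R)$. Then $p'$ lies strictly between $p$ and $p''$. At $p'$ and $p''$ we have
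$$\lambda_1',\lambda_2'\geq\mu/4,\qquad\lambda_3'\geq R-4(m+1)\mu\geq R/2.$$
So both points lie in the interior of the last triangle, and their fibres are contained in $\mathcal B(R)\cap\Delta_-\subset P_k$.

We claim that all fibres over the segment $[p,p'']$ lie in $P_k$. The hexagon and the four inequalities defining $P_k$ are convex conditions, so only the condition $q_kz\in M_\eps$ has to be checked. By Lemma \ref{lem:gallery}(b), the sum of any two coordinates with respect to any triangle is at least $\kappa R_0/2$ at $p$ and at $p''$. The same then holds on the segment. So every point of the segment has, in a triangle containing it, two coordinates which are at least $\kappa R_0/4\geq d$. Its fibre has norm at most $e^{-d}$ in the piece whose core contains the remaining axis. This proves the claim.

Let $U$ denote the maximum of $\varphi$ on the fibres of $\Log$. Apply Lemma \ref{lem:hull} on $V(20\mu)\times\{w\}$ for each $w$ with $|w|=e^{-R}$. We obtain
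$$\max_{K_{k+1}}\varphi\leq U(p')\qquad\text{and}\qquad U(p'')\leq U(p').$$
Since $U$ is convex on $[p,p'']$, the second inequality implies $U(p')\leq U(p)=\max_{K_k}\varphi$.
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{thm:main}}
By Proposition \ref{prop:hull}, the holomorphically convex hull of $K_0$ contains all the tori $K_k$. In particular they lie in one component of $D$, and we replace $D$ by this component. The continuous function $\nu\circ q$ equals $R_k$ on $K_k$, so the hull is not compact. This proves (ii).

By Proposition \ref{prop:stein}, every compact subset of $D$ lies in a Stein open subset, hence also in a relatively compact one. Choosing such sets inductively and taking the components containing $K_0$ gives (i).

By Proposition \ref{prop:embed}, $q$ is an open embedding of $D$ into $M_\eps\setminus E$. So $\pi\circ q$ embeds $D$ as a relatively compact open subset of $X'\setminus\{0\}$. The point $0$ is singular, as otherwise $D$ would be Stein by \cite{DG}. This proves (iii).

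Proposition \ref{prop:embed} also shows that $q(D)$ contains no fixed point of $\iota$, since nearby points would otherwise be identified. Hence $q(D)\cap\iota q(D)=\emptyset$, and $D$ embeds as a relatively compact open subset of the regular part of $X$. Together with Proposition \ref{prop:rational}, this proves (iv). \qed

\subsection{Proofs of Corollary \ref{cor:dim} and Corollary \ref{cor:serre}}
The space $X\times\C^{n-3}$ is Stein and has rational singularities. Its open subset $D\times\C^{n-3}$ is the increasing union of the Stein sets $D_j\times\C^{n-3}$. It is not Stein, because it contains $D$ as a closed submanifold. This proves Corollary \ref{cor:dim}.

Since $D$ lies in the regular part of $X$, the operators $\dq_w$ and $\dq_s$ agree on $D$ and compute the usual sheaf cohomology. The form $dx\wedge dy\wedge dw/(xyw)$ extends to $V\times\C^*$ without zeros or poles. Monomial changes of coordinates preserve it up to sign, and the signs can be adjusted along the chain. So the canonical bundle of $D$ is trivial. By (E) and Theorem \ref{thm:main},
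$$H^{3,1}_{w,loc}(D)\cong H^{0,1}_{s,loc}(D)\cong H^1(D,\OO)\neq0.$$
Let $\omega$ be a $\dq$-closed, locally square-integrable form of bidegree $(0,1)$ or $(3,1)$. Solve $\dq f_j=\omega$ on $D_{j+1}$, and choose $\chi_j\in C^\infty_{cpt}(D_{j+1})$ equal to $1$ on $D_j$. Then $\dq(\chi_jf_j)\to\omega$ in $L^2_{loc}$. So the exact forms are dense, and the topology on both groups is indiscrete.

Finally, a $\dq$-closed form of bidegree $(0,2)$ or $(3,2)$ with compact support is supported in some $D_j$. On a Stein threefold such a form is $\dq$-exact with compact support. Hence $H^{0,2}_{s,cpt}(D)=H^{3,2}_{w,cpt}(D)=0$. \qed

\end{document}
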